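\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\sL}{\mathsf L}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bh}{\mathbf h}
\newcommand{\bff}{\mathbf f}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
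\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Optimal mixing within a phase for spin systems\\ on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Glauber dynamics for an arbitrary spin system with positive weights on a random $d$-regular graph, for any $d\ge3$. Each fixed point of the tree recursion describes a phase. Suppose that the fixed point is linearly stable and that its tree measure is non-reconstructible. We prove that, from every configuration having roughly the local statistics of the phase, the dynamics reaches the Gibbs measure conditioned on the phase in time $O(\log n)$, and remains there for an exponentially long time. No monotonicity is assumed, and there is no further condition on the degree or the temperature.

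For the ferromagnetic Potts model this covers the ordered phases for all $\beta>\beta_u$ and the disordered phase for all $\beta<\beta_s$, and it gives a sampler using $O(n\log n)$ updates at every non-critical temperature. It also shows that tree uniqueness with a stable fixed point implies optimal worst-case mixing, for every such spin system. The proof studies the extremal function of a log-Sobolev problem in which vertices may be pinned at a small price.
\end{abstract}

\tableofcontents

\section{Introduction}

A spin system with several phases is expected to relax on two very different time scales. Passing from one phase to another takes time exponential in the size of the system. On a graph with no large-scale geometry, a chain that has already selected a phase should forget everything else about its initial state as quickly as it would at high temperature. The first half of this picture follows from a bottleneck estimate. The second half is harder to justify, since the standard criteria for fast mixing concern the worst initial state and fail as soon as a second phase exists. It is also the half that matters for low-temperature sampling.

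Random regular graphs have been a main testing ground. For the Ising model, Gheissari and Sinclair \cite{GS22} proved rapid convergence from the all-plus state at low enough temperature. Gheissari, Sly and Sohn \cite{GSS25} obtained the optimal time $O(\log n)$ from biased states, also for the Potts model, when $d\ge7$ and $\beta\gtrsim(\log d)/d$. Li and Sly \cite{LS26}, whose paper is the starting point of this one, and concurrently Paliy and Sohn \cite{PS26}, reached the scale $\beta= C/d$ for large $C$ and $d$. These results need the phase to be strongly ordered. Galanis and \v{S}tefankovi\v{c} \cite{GS26} recently covered the whole low-temperature regime for three monotone systems (the Ising, random-cluster and bipartite hard-core models), with the time bound $n^{1/2+o(1)}$ in our normalization.

Much less is known without monotonicity. For the Potts model with $q\ge3$ colors, the ordered phases are metastable for $\beta>\beta_u$ and the disordered phase is metastable for $\beta<\beta_s$ \cite{GSVY16,CGG23}. We know of no earlier bound for Potts Glauber dynamics inside these phases that covers either range. Even for $\beta<\beta_u$, where there is only one phase, a polylogarithmic bound has only just been proved, by Blanca, Gheissari, Park and Zhang \cite{BGPZ26}. The optimal bound throughout uniqueness is known for the Ising model \cite{MS13}, by a proof that relies on monotonicity.

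In this paper we prove the optimal bound for general spin systems, under two conditions that involve only the infinite tree. The first says that the phase is linearly stable, and the second that its tree measure is extremal. For the Potts model these conditions hold throughout the two metastable ranges.

\subsection{Main results}

Fix $d\ge3$ and $q\ge2$, and put $b=d-1$. A spin system consists of positive weights $\mathsf a$ on $[q]$ and a symmetric $q\times q$ matrix $\mathsf B$ with positive entries. Its Gibbs measure on a graph $G=(V,E)$ with $n$ vertices is
\[
\pi_G(\sigma)\propto\prod_{v\in V}\mathsf a(\sigma_v)\prod_{uv\in E}\mathsf B(\sigma_u,\sigma_v),\qquad \sigma\in[q]^V .
\]
In the Glauber dynamics $(X_t)_{t\ge0}$, each spin is resampled at rate one from its conditional law given the others. We write $G\sim\mathcal G_d(n)$ for a uniformly random $d$-regular graph, and $\T$ for the $d$-regular tree with root $o$.

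Let $\mathbf m\propto\mathsf a\,(\mathsf B\mathbf m)^b$ be a fixed point of the tree recursion. Define a probability vector $p\propto\mathbf m\,(\mathsf B\mathbf m)$ and a symmetric matrix $K(a,a')\propto\mathsf B(a,a')/(\mathsf B\mathbf m(a)\,\mathsf B\mathbf m(a'))$, scaled so that $M(a,a')=K(a,a')p(a')$ is stochastic. On a $d$-regular graph,
\[
\pi_G(\sigma)\propto\psi(\sigma):=\prod_{v\in V}p(\sigma_v)\prod_{uv\in E}K(\sigma_u,\sigma_v).
\]
We call any such pair $(p,K)$ a \emph{phase}. Its tree measure $\mu$ is the Markov chain indexed by $\T$ with marginal $p$ and transition matrix $M$.

\begin{defn}
Let $\lambda$ be the largest modulus of a nontrivial eigenvalue of $M$. The phase is \emph{stable} if $b\lambda<1$. It is \emph{pure} if $\mu$ is non-reconstructible, that is, if the conditional law of $\sigma_o$ given the spins at distance $h$ converges to $p$ in probability as $h\to\infty$.
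\end{defn}

Let $\rho_\sigma$ be the empirical distribution of the spins of $\sigma$. For a small constant $\delta$, put
\[
\Omega^*=\{\sigma:\mathsf{TV}(\rho_\sigma,p)\le\delta\},\qquad \pi_*=\pi_G(\,\cdot\mid\Omega^*).
\]
Let $\iota:\T\to G$ be a uniformly random covering map. Let $\Omega_{R,\epsilon}$ be the set of $\sigma$ such that the law of $\sigma\circ\iota$ on the ball $B(o,R)$ is within total variation distance $\epsilon$ of $\mu$. Thus a configuration lies in $\Omega_{R,\epsilon}$ when its depth-$R$ patterns have nearly the right frequencies.

\begin{thm}\label{thm:main}
Let $\cM$ be a compact set of stable pure phases, for instance a single one. There are $\delta,\epsilon>0$ and $R_0,L<\infty$ such that, with probability $1-o(1)$ over $G\sim\mathcal G_d(n)$, the following hold for every phase in $\cM$.
\begin{enumerate}
\item[(1)] $\pi_*(\Omega_{R_0,\epsilon/2})\ge1-e^{-n/L}$.
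\item[(2)] For every $x_0\in\Omega_{R_0,\epsilon}$,
\[
\mathsf{TV}\big(\Pb_{x_0}(X_t\in\cdot),\pi_*\big)\le n^{-10}\quad\text{for all}\quad L\log n\le t\le e^{n/L}.
\]
\end{enumerate}
\end{thm}

The order $\log n$ is optimal. The theorem implies in particular that if an adversary changes a small linear number of spins in a sample from $\pi_*$, the dynamics repairs the damage in time $O(\log n)$.

\begin{cor}\label{cor:unique}
Suppose that a spin system has a unique Gibbs measure on $\T$ and that its phase is stable. With probability $1-o(1)$, its Glauber dynamics on $G\sim\mathcal G_d(n)$ has worst-case mixing time $O(\log n)$.
\end{cor}

For the ferromagnetic Potts model this sharpens the bound of \cite{BGPZ26} to the optimal order. By \cite{WXY26}, it also applies to the antiferromagnetic Potts model at every temperature strictly above the conjectured uniqueness threshold.

The ferromagnetic Potts model has $\mathsf B(a,a')=e^{\beta\one\{a=a'\}}$ and $\mathsf a\equiv1$. For $q\ge3$ it has three thresholds $\beta_u<\beta_c<\beta_s$: the tree uniqueness threshold, the order--disorder transition, and $\beta_s=\log(1+q/(d-2))$. A phase is called \emph{dominant} if it maximizes the annealed free energy; see \eqref{eq:Psi}.

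\begin{cor}\label{cor:ferro}
Theorem~\ref{thm:main} applies to the following phases, for every $d\ge3$.
\begin{enumerate}
\item[(1)] The ordered phases of the Potts model for every $\beta>\beta_u$, and its disordered phase for every $\beta<\beta_s$.
\item[(2)] Every stable dominant phase of a spin system with $\mathsf B$ positive semidefinite.
\end{enumerate}
\end{cor}

A phase can be reached from a simple initial state with a bounded number of parameter changes. Put $K_s=1-s+sK$ for $0\le s\le1$.

\begin{cor}\label{cor:sample}
In each case below there are constants $J,L$ such that, with probability $1-o(1)$ over $G$, the output is within $n^{-9}$ of the stated law in total variation.
\begin{enumerate}
\item[(1)] For a stable pure phase, start from $p^{\otimes V}$ and run the dynamics of $(p,K_{j/J})$ for time $L\log n$, for $j=1,\dots,J$. This samples $\pi_*$.
\item[(2)] For the Potts model with $\beta>\beta_u$, start from any configuration, and lower an external field on color $1$ from a large constant to zero in $J$ stages of length $L\log n$. This samples the ordered phase of color $1$.
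\item[(3)] For every $\beta\ne\beta_c$, the Potts measure $\pi_G$ can be sampled with $O(n\log n)$ single-site updates.
\end{enumerate}
\end{cor}

For comparison, the random-cluster phase samplers of \cite{GS26} use $n^{3/2+o(1)}$ updates.

\begin{remark}
For ferromagnets the hypotheses are the expected ones. A fixed point with $b\lambda>1$ is not a local maximum of the annealed free energy \cite{GSVY16}, and a uniform spectral gap forces point-to-set correlations to decay \cite{BKMP05}. For antiferromagnets one expects negative eigenvalues down to $-b^{-1/2}$ to be harmless; compare the sampler for colorings in \cite{GZ26}. We do not treat that range, nor hard constraints, and our constants are not explicit. Unlike \cite{GSS25,LS26}, we describe the initial states by their local statistics and not by their magnetization. In particular, we do not prove that the field in Corollary~\ref{cor:sample}(2) can be omitted when the chain starts from a monochromatic state.
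\end{remark}

\subsection{Heuristics and proof overview}\label{sec:overview}

Two facts drive the proof. First, in a stable pure phase the information that the spins at distance $h$ carry about the root decays roughly like $(b\lambda^2)^h$, which beats the volume $b^h$. Second, a region that does not look like the phase can sustain itself only where it branches. Small subsets of $G$ are nearly forests, so such a region erodes from its leaves. Versions of this second observation underlie \cite{GSS25,LS26}.

Without monotonicity we know no coupling whose disagreements are subcritical, so we prove a log-Sobolev inequality instead. For a directed edge $e=(u,v)$ of $\T$, let $\T_e$ be the half-tree rooted at the head $v$ and pointing away from $u$. The \emph{message} $x_e^h(\sigma):[q]\to\mathbb R$ is defined by requiring $(1+x_e^h)p$ to be the $\mu$-law of $\sigma_v$ given the spins at depth $h$ in $\T_e$. Messages on $G$ are defined by lifting to $\T$, and $|x|$ denotes the $L^2(p)$ norm. For a small constant $\delta_0$, an edge is \emph{$h$-bad} if $|x_e^h|>\delta_0$. We will fix a large constant $r$, and \emph{bad} will mean $r$-bad. Put $\theta=e^{-r^2}$ and
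\[
N(\sigma)=\sum_e\min\big\{1,(2|x_e^r|/\delta_0-1)_+\big\},\qquad U=(N-2\theta n)_+ .
\]
The function $N$ bounds the number of bad edges, and the potential $U$ penalizes leaving the phase.

Normalize the weights by $\pi=\psi/\psi(\Omega^*)$. This is a measure on all of $[q]^V$, which agrees with $\pi_*$ on $\Omega^*$ and satisfies $|\log\pi(\sigma)|\le Cn$. Let $\sigma^{v,a}$ be $\sigma$ with the spin at $v$ set to $a$, and define
\[
\sL_vf(\sigma)=\sum_a\sqrt{\frac{\psi(\sigma^{v,a})}{\psi(\sigma)}}\,\big(f(\sigma)-f(\sigma^{v,a})\big),\qquad \sL_A=\sum_{v\in A}\sL_v,\qquad \cE(f)=\ip f{\sL_Vf}_\pi .
\]
The form $\cE$ is within a constant factor of the Dirichlet form of the Glauber dynamics. The theorem follows from the next two propositions.

\begin{proposition}\label{prop:static}
If $\delta$ is small, then for all $R,\epsilon$ there is $c>0$ such that, with probability $1-o(1)$, every phase in $\cM$ satisfies $\pi_*(\Omega_{R,\epsilon})\ge1-e^{-cn}$.
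\end{proposition}

\begin{proposition}\label{prop:lsi}
For every large $r$ there are $\alpha,c>0$ such that, with probability $1-o(1)$, the following hold for every phase in $\cM$. The second smallest eigenvalue of $\sL_V+U$ is at least $c$, and
\[
\alpha\,\pi(f^2\log f^2)\le\cE(f)+\pi(Uf^2)+e^{-cn}\qquad\text{whenever }\pi(f^2)=1 .
\]
\end{proposition}

To prove Proposition~\ref{prop:lsi} we study an extremal function, following Rothaus \cite{Rot81}. The main new device is to let the minimizer also pin vertices, at a small price per vertex. Minimality then controls the energy of any test function on any adaptively explored set. This shows that the gradient of the minimizer does not concentrate on large bad clusters (Section~\ref{sec:bad}). It also lets us discard all long-range terms in a Bochner identity. What remains is a local quantity, and we show that it has the wrong sign by a computation on the tree (Section~\ref{sec:var}). The use of a Bochner identity comes from \cite{BE85,BCDP06}, and its localization is in the spirit of Knabe \cite{Kna88}. The final step is analogous to Varadhan's analysis of closed forms \cite{Var93}.

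\begin{proof}[Proof of Theorem~\ref{thm:main}]
Item (1) follows from Proposition~\ref{prop:static}. Put
\[
\Phi(\sigma)=\max\big\{\mathsf{TV}(\rho_\sigma,p)/\delta,\ N(\sigma)/(\theta n)\big\}.
\]
By Lemma~\ref{lem:decay} below, for large $r$ there is $\epsilon_1>0$ with $\Omega_{r+1,\epsilon_1}\subseteq\{\Phi\le1/4\}$. Hence, for some $c_1>0$,
\begin{equation}\label{eq:barrier}
\pi(\Phi\le1/4)\ge1-e^{-c_1n},\qquad \pi(1/4<\Phi\le1)\le e^{-c_1n}.
\end{equation}
Let $\nu_t$ be the law of $X_t$, and let $\mathsf h(t)=\sum_\sigma\nu_t(\sigma)\log(\nu_t(\sigma)/\pi(\sigma))$. The entropy dissipation is at least a constant times $\cE(\sqrt{\nu_t/\pi})$. So Proposition~\ref{prop:lsi} gives
\begin{equation}\label{eq:entropy}
\mathsf h(t)\le C_1ne^{-t/C_1}+C_1\sup_{s\le t}\Eb\, U(X_s)+C_1e^{-cn}.
\end{equation}

We use two standard facts about bounded times $t\le T$. First, if $F$ is $O(1/n)$-Lipschitz in Hamming distance, then $F(X_t)$ is within any fixed distance of its mean, except with exponentially small probability. Indeed, the associated martingale has jumps of size $O(e^{dT}/n)$ at rate at most $n$. Second, information spreads at finite speed, $G$ is locally tree-like, and $\mu$ is stationary for the dynamics on $\T$. So for any $T_0$ we can choose $R_0$ and $\epsilon$ such that $\Eb\,\Phi(X_t)\le1/2$ for all $t\le T_0$ and $x_0\in\Omega_{R_0,\epsilon}$.

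Choose $T_0$ with $C_1e^{-T_0/C_1}\le c_1/2$, and then $R_0,\epsilon$ as above. Let $c_2$ satisfy $\pi_*(\Omega_{R_0,\epsilon/2}^c)\le e^{-c_2n}$, and choose $T_1\ge T_0$ with $C_1e^{-T_1/C_1}\le c_2/4$.

We claim that $\Eb\,\Phi(X_t)<3/4$ for $t\le T_1$. Otherwise let $t\in(T_0,T_1]$ be the first time of equality. Up to time $t$, concentration gives $\Eb\, U=o(1)$, so $\mathsf h(t)\le c_1n/2+o(1)$. But $\nu_t$ gives mass $1-o(1)$ to $\{1/4<\Phi\le1\}$, so \eqref{eq:barrier} and the log-sum inequality give $\mathsf h(t)\ge(c_1-o(1))n$. This proves the claim.

It follows that $\mathsf h(T_1)\le c_2n/4+o(1)$. By the log-sum inequality again, $X_{T_1}\in\Omega_{R_0,\epsilon/2}$ with probability at least $1/2$. By concentration, $X_{T_1}\in\Omega_{R_0,\epsilon}$ except with exponentially small probability. Restarting at multiples of $T_1$ gives $\Pb(\Phi(X_t)>1)\le(1+t)e^{-c_3n}$ for all $t$.

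For large $L$ and $L\log n\le t\le e^{n/L}$, \eqref{eq:entropy} now yields $\mathsf h(t)\le n^{-21}$. Conditioning $\nu_t$ on $\Omega^*$ changes $\nu_t$ and $\mathsf h(t)$ by exponentially small amounts, and turns $\mathsf h(t)$ into the relative entropy with respect to $\pi_*$. Pinsker's inequality proves (2).
\end{proof}

\begin{proof}[Proof of the corollaries]
Under uniqueness, the marginal of an edge converges uniformly over boundary conditions. Since $K>0$, this forces $\sup_\sigma|x_e^h|\to0$. So the phase is pure, and $U\equiv0$ for large $r$. The spectral gap in Proposition~\ref{prop:lsi} and \eqref{eq:barrier} show that $\pi_G(\Phi>1)$ is exponentially small. Thus $\mathsf h(t)=\KL(\nu_t\|\pi_G)+o(1)$. As \eqref{eq:entropy} holds for every initial state, Corollary~\ref{cor:unique} follows.

Corollary~\ref{cor:ferro} follows from Lemmas~\ref{lem:dominant} and \ref{lem:potts}.

For Corollary~\ref{cor:sample}, apply Theorem~\ref{thm:main} to a continuous path of stable pure phases. On a fine enough finite grid, the set $\Omega_{R_0,\epsilon/2}$ of each phase lies in the set $\Omega_{R_0,\epsilon}$ of the next. So each stage hands a valid initial state to the next, except with probability $2n^{-10}$. The paths for (1) and (2) are supplied by Lemmas~\ref{lem:dilute} and \ref{lem:potts}. In (2) the first stage is covered by the proof of Corollary~\ref{cor:unique}, since a large field gives Dobrushin uniqueness. For (3) we use the following result of \cite{GSVY16}. With probability $1-o(1)$, all but an exponentially small part of $\pi_G$ lies on configurations with $\rho_\sigma$ close to the disordered marginal if $\beta<\beta_c$, and close to one of the $q$ ordered marginals if $\beta>\beta_c$. It therefore suffices to sample one phase and permute the colors uniformly.
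\end{proof}

\subsection{Notation}

Constants $C,c$ depend only on $d,q,\cM$, and constants $C_r,c_r$ may also depend on $r$. All estimates are uniform over $\cM$. By Lemma~\ref{lem:dilute} we may assume that $\cM$ contains $(p,K_s)$ whenever it contains $(p,K)$.

A \emph{descendant} of a directed edge $e$ at depth $j$ is the last edge of a non-backtracking walk that continues $e$ by $j$ steps. In a tree we identify it with its head. We write $\T_e^R$ for the vertices of $\T_e$ at depth less than $R$.

Norms and inner products of functions of $\sigma$ are taken in $L^2(\pi)$. Let $\sE_A$ be the conditional expectation given the spins outside $A$. Put
\[
\nabla_v=\sL_v^{1/2},\qquad \Gamma_Ag(\sigma)=\frac12\sum_{v\in A}\sum_a\sqrt{\frac{\psi(\sigma^{v,a})}{\psi(\sigma)}}\,\big(g(\sigma^{v,a})-g(\sigma)\big)^2,
\]
so that $\pi(\Gamma_Ag)=\ip g{\sL_Ag}$. The operators $\nabla_u$ and $\nabla_v$ commute unless $u\sim v$.

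A set $A$ \emph{has gap} $\gamma$, for given spins outside $A$, if $\sL_A\succeq\gamma(I-\sE_A)$. We use the following standard facts \cite{Mar99}. Sets of bounded size have gap and log-Sobolev constant bounded below. Both constants tensorize, and are stable under bounded changes of the weights. A cycle with bounded external fields has gap bounded below, uniformly in its length. Finally, by canonical paths in depth-first order \cite{BKMP05}, a tree of depth $R$ has gap at least $e^{-CR}$ for all boundary conditions.

\section{Preliminary results}

This section collects the estimates on the tree.

\subsection{Cavity messages}

The message of an edge is obtained from the messages $x_1,\dots,x_b$ of its descendants at depth one by $1+x=z^{-1}\prod_i(1+Mx_i)$, where $z$ is the normalizing constant. Each factor lies between $\min K$ and $\max K$. Expanding the product gives
\begin{equation}\label{eq:bp}
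\Big|x-\sum_iMx_i\Big|+|z-1|\le C\sum_{i\ne j}|x_i||x_j| .
\end{equation}

\begin{lemma}\label{lem:contract}
There are $\delta_0,\omega\in(0,1)$ with the following property. Feed arbitrary messages into the recursion at depth $j$. If all have norm at most $\delta_0$, the output has norm at most $\omega^j\delta_0$. If all but one do, it has norm at most $C\omega^j$.
\end{lemma}

\begin{proof}
Fix $\omega\in(b\lambda,1)$. For small $\delta_0$, the first claim follows from \eqref{eq:bp} by induction. For the second, let $y_i$ be the norm of the message $i$ levels above the exceptional input. Then $y_{i+1}\le(\lambda+C\delta_0)y_i+\omega^{i+1}\delta_0$, and $\lambda+C\delta_0<\omega$.
\end{proof}

Fix $k$ with $C\omega^k\le\delta_0/2$. Then
\begin{equation}\label{eq:branch}
|x_e^{h+k}|>\delta_0/2\quad\Longrightarrow\quad e\text{ has two $h$-bad descendants at depth }k .
\end{equation}
We will also use that the $\mu$-law of the spins in $\T_e$, given all the other spins, has density at most $\max K$ with respect to its marginal.

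\begin{lemma}\label{lem:decay}
There is $\eta<1/b$ such that $\mu(|x_e^h|^2)\le C\eta^h$. Moreover,
\[
\mathsf p_h:=\mu\big(|x_e^h|>\delta_0/2\big)\le C\exp(-c\,2^{h/k}).
\]
\end{lemma}

\begin{proof}
The first claim is the linearization used in robust reconstruction \cite{JM04}. The sequence $\mathsf v_h=\mu(|x_e^h|^2)$ decreases to zero by purity, uniformly on $\cM$ by Dini's theorem. The joint law of $x_1,\dots,x_b$ has density $z$ with respect to the product of their centered marginals. So \eqref{eq:bp} gives $\sqrt{\mathsf v_{h+1}}\le\sqrt{b\lambda^2\mathsf v_h}+C\mathsf v_h$, and any $\eta\in(b\lambda^2,1/b)$ works. For the second claim, \eqref{eq:branch} gives $\mathsf p_{h+k}\le C\mathsf p_h^2$, and $\mathsf p_h\to0$.
\end{proof}

Fix $\zeta\in(0,1/4)$ such that $\eta\,b^{1/(1-\zeta)}<1$.

\subsection{Poincar\'e inequalities on pruned trees}

Even a typical boundary condition contains rare regions on which the dynamics is slow. We remove them by pruning.

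Let $\ell\ge2k$ be a constant, chosen below independently of $r$. Fix the spins at depth $R>r$ of $\T_e$, and call the descendants at depth $R-r$ \emph{tips}. Mark the bad tips. Moving upward, mark a vertex if it has two marked descendants within depth $\ell$, neither of which descends from the other. The \emph{pruned tree} $\widetilde\T_e^R$ is obtained from $\T_e^R$ by deleting the marked vertices and all their descendants. It depends only on the spins at depth $R$.

Put $m_R=2^{\zeta R/(2\ell)}$. A \emph{witness} is a subtree of $\T_e$ containing the root, whose leaves are $m\ge m_R$ bad tips, and which has at most $3\ell m$ vertices. Let $\cB_R(e)$ be the event that a witness exists.

\begin{lemma}\label{lem:witness}
Let $r$ be large and then $R$ large. Then $\mu(\cB_R(e))\le e^{-m_R}$. Outside $\cB_R(e)$, the pruned tree contains $\T_e^{(1-\zeta)R}$, and $|x_e^R|\le\omega^{R/2}$.
\end{lemma}

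\begin{proof}
There are at most $(4d)^{3\ell m}$ rooted subtrees with at most $3\ell m$ vertices. Any $m$ given tips are all bad with probability at most $(C\mathsf p_r)^m$. This gives the first claim.

Unfolding the definition of a marked vertex at depth at most $(1-\zeta)R$ gives a subtree with $m\ge m_R$ bad tips and at most $2\ell m$ vertices. Joining it to the root gives a witness. So outside $\cB_R(e)$ there is no such vertex. By \eqref{eq:branch}, a vertex $jk$ levels above the tips is marked if it is $(r+jk)$-bad. The last claim now follows from Lemma~\ref{lem:contract}.
\end{proof}

The next proof adapts the recursion of Martinelli, Sinclair and Weitz \cite{MSW04}.

\begin{lemma}\label{lem:pruned}
If $\ell$ is large, then for every $r$ there is $\gamma>0$ such that $\widetilde\T_e^R$ has gap $\gamma$, for every $R$ and all values of the spins outside it. The same holds for a single vertex or a cycle together with pruned trees attached to it.
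\end{lemma}

\begin{proof}
Write $T=\widetilde\T_e^R$, and let $T_w$ be its subtree rooted at $w$. A \emph{hole} is a marked vertex whose parent lies in $T$. Each $w\in T$ has at most one hole within depth $\ell$. Let $y_w$ be the message of $T_w$ under the given boundary condition.

We first claim that $|y_w|\le\delta_0$ if $w\in T$ lies at or above the tips and has no hole within depth $k$. Within $k$ levels of the tips, this is the first part of Lemma~\ref{lem:contract}. Higher up, all but one of the descendants of $w$ at depth $k$ satisfy the hypothesis of the claim, so it follows by induction from the second part.

Fix a large $j$, and then $\ell\ge3j+2k$ with $\omega^{\ell-3j-k}\le b^{-3j}$. Let $w\in T$ be at least $\ell$ levels above the tips. We show that, conditionally on the spins outside $T_w$, every function $\xi$ of $\sigma_w$ satisfies
\begin{equation}\label{eq:vm}
\Var\big(\Eb[\xi\mid\text{spins at depth }3j\text{ in }T_w]\big)\le\varepsilon_j\Var(\xi),\qquad \varepsilon_j=C(j^2\omega^{2j}+b^{2j}\mathsf p_j).
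\end{equation}
Let $z$ be the hole within depth $\ell$ of $w$, if there is one. By the claim, the vertices of $T_w$ at depth $3j$ that are off the path to $z$ have $|y|\le b^{-3j}$. So the law of the spins of $T_w$ down to depth $3j$ has density at most $C$ with respect to $\mu$. Hence, except with probability $Cb^{2j}\mathsf p_j$, no vertex at depth $2j$ off the path to $z$ is $j$-bad.

On this event, compute messages from the spins at depth $3j$. Those off the path at depth at most $j$ have norm at most $\omega^j$. If $z$ is absent or deeper than $j$, the message at $w$ has norm at most $C\omega^j$. Otherwise, replacing the messages entering the path by zero changes the weight of each configuration on the path by a factor $1+O(j\omega^j)$. In both cases the conditional law of $\sigma_w$ is within $Cj\omega^j$ of a fixed law. Since the law of $\sigma_w$ is bounded below, \eqref{eq:vm} follows.

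For a function $f$, let $a_w=\|(\sE_{T_w\setminus w}-\sE_{T_w})f\|^2$. Reveal the spins level by level. The subtrees below a level are conditionally independent, so tensorization of variance gives $\Var f\le\sum_wa_w$. For the same reason, the part of the variance of $f$ on $T_w$ explained by depths $0,\dots,3j$ is at most $\sum_ua_u$, summed over $u\in T_w$ at those depths.

Take $\xi=(\sE_{T_w\setminus w}-\sE_{T_w})f$, and let $A$ be the top $3j$ levels of $T_w$. Then $a_w=\ip\xi{f-\sE_Af}+\ip{\sE_A\xi}f$. By \eqref{eq:vm} and Cauchy--Schwarz,
\[
a_w\le2\|f-\sE_Af\|^2+2\varepsilon_j\sum_{u\in T_w:\,\dist(u,w)\le3j}a_u .
\]
For the remaining $w$, the set $T_w$ has bounded size, and $a_w\le C_r\ip f{\sL_{T_w}f}$. Sum over $w$. Each $a_u$ appears at most $3j+1$ times on the right, and $2\varepsilon_j(3j+1)\le1/2$ for large $j$. This proves the first assertion.

For the second, condition on the central vertex or cycle. The conditional variance is controlled by tensorization. The marginal on the center is a spin system with bounded fields, so it has a uniform gap. Its Dirichlet term at a vertex $v$ is at most $C\|f-\sE_{A_v}f\|^2$, where $A_v$ consists of $v$ and the trees attached to $v$. Finally, $A_v$ has a uniform gap, since deleting the edges at $v$ is a bounded change of weights.
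\end{proof}

\subsection{Examples of stable pure phases}

\begin{lemma}\label{lem:dilute}
If $(p,K)$ is stable and pure, then so is $(p,K_s)$ for $0\le s\le1$.
\end{lemma}

\begin{proof}
The nontrivial eigenvalues are multiplied by $s$. The new chain uses $M$ on each edge with probability $s$, and otherwise draws a fresh spin from $p$. Given these choices, the spins at depth $h$ consist of a subset of those of the original chain, together with independent data.
\end{proof}

Let $\mu_2(a,a')=p(a)K(a,a')p(a')$. For a symmetric law $\nu$ on $[q]^2$ with marginal $\rho$, put
\begin{equation}\label{eq:Psi}
\Psi(\nu)=b\KL(\rho\|p)-\tfrac d2\KL(\nu\|\mu_2).
\end{equation}
By Stirling's formula, in the configuration model the expected total $\psi$-weight of the configurations with edge statistics $\nu$ is $e^{n\Psi(\nu)+O(\log n)}$. So the phase is dominant exactly when $\Psi\le0$. The next proof uses the link between dominance and matrix norms from \cite{GSVY16}.

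\begin{lemma}\label{lem:dominant}
If $\mathsf B$ is positive semidefinite, every dominant phase is pure.
\end{lemma}

\begin{proof}
For $f>0$, take $\nu\propto f(a)f(a')\mu_2(a,a')$. Then $\Psi(\nu)\le0$ gives
\[
\log\ip f{Mf}_p\le2\rho(\log f)-\tfrac{2b}d\KL(\rho\|p)\le\log\|f\|_{L^{d/b}(p)}^2 .
\]
Since $M\succeq0$, we get $\ip f{Mg}_p\le\|f\|_{d/b}\|g\|_{d/b}$. For a positive law $\rho$, take $f=(\rho/p)^{b/d}$ and $g=(\rho M/p)^{b/d}$. The entropy inequality for the law $\rho(a)M(a,a')$ and the function $\log f(a)+\log g(a')$ yields $\KL(\rho M\|p)\le\KL(\rho\|p)/b$.

Let $I_h$ be the mutual information between the root of $\T_e$ and its spins at depth $h$. Let $Y_1,\dots,Y_b$ be the spins at depth $h+1$ in the $b$ branches. They are independent given the root, and each carries information at most $I_h/b$ about it. So $I_{h+1}\le I_h-I(Y_1;Y_2)$, and $I(Y_1;Y_2)\to0$. The law of $(Y_1,Y_2)$ has the bounded density $1+\ip{Mx_1}{Mx_2}_p$ with respect to the product of its marginals. Hence its $\chi^2$-divergence tends to zero. This divergence is the squared Hilbert--Schmidt norm of the covariance of $Mx_1$. So $Mx_1\to0$ in $L^2$, and therefore $x_e^{h+1}\to0$.
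\end{proof}

\begin{lemma}\label{lem:potts}
The disordered Potts phase is stable and pure for $\beta<\beta_s$. For $\beta>\beta_u$ and every field $h\ge0$ on color $1$, the ordered phase is stable and pure, and it is continuous in $h$.
\end{lemma}

\begin{proof}
The vector $\mathbf m\propto(y,1,\dots,1)$, with $y=e^z\ge1$, is a fixed point when $z=h+F(z)$, where
\[
F(z)=b\log\frac{e^\beta y+q-1}{y+e^\beta+q-2},\qquad
\frac{F'(z)}b=\frac{(e^\beta-1)(e^\beta+q-1)y}{(e^\beta y+q-1)(y+e^\beta+q-2)} .
\]
The total variation distance between rows $1$ and $a\ne1$ of $M$ equals $F'(z)/b$. Between two other rows it equals $(e^\beta-1)/(y+e^\beta+q-2)$, which is no larger. So if $F'(z)<1$, the phase is stable. It is also pure, since coupling two broadcasts down the tree gives a subcritical set of disagreements.

The disordered phase has $z=0$, and $F'(0)<1$ exactly when $\beta<\beta_s$. The ordered phase is the largest solution $z_h$. For $\beta>\beta_u$ we have $F(z)>z$ for some $z>0$ \cite{Hag96}. As $F(0)=0$, the derivative exceeds $1$ somewhere in $(0,z_0)$, and is below $1$ at a later point of this interval. Since $F'$ is unimodal, $F'<1$ on $[z_0,\infty)$. This gives stability, purity and continuity for all $h\ge0$.
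\end{proof}

\section{Structural results for random regular graphs}

We work in the configuration model, which is simple with probability bounded below. The \emph{excess} of a graph is its number of edges minus its number of vertices.

\begin{defn}\label{def:typical}
A $d$-regular graph is \emph{typical} if
\begin{enumerate}
\item[(1)] every subgraph on $j\le n/2$ vertices has excess at most $C_d\,j/\log(n/j)$;
\item[(2)] it has at most $\sqrt n$ cycles of length at most $\log\log n$.
\end{enumerate}
\end{defn}

\begin{lemma}
For a large constant $C_d$, the graph $G\sim\mathcal G_d(n)$ is typical with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Pair the half-edges of a $j$-set one at a time. Each lands in the set with probability at most $j/n$. So the expected number of $j$-sets with excess at least $i$ is at most $(2^de)^j(j/n)^i$. For an integer $i>C_dj/\log(n/j)$, this is at most $2^{-j}(j/n)^{1/2}$. Summing over $j$ proves (1). Item (2) follows from the first moment.
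\end{proof}

From now on $G$ is typical and $n$ is large. The following closure is a simpler relative of the path-bootstrap closure of \cite{LS26}. For small $\kappa>0$, a set $S$ is \emph{$\kappa$-closed} if it contains every non-backtracking walk of length at most $1/\kappa$ whose endpoints lie in $S$. Let $\overline S$ be the smallest $\kappa$-closed set containing $S$. Vertices outside $S$ are \emph{free}. A \emph{defect} is a free vertex with a neighbor in $S$, or a free cycle of length at most $1/(4\kappa)$.

\begin{lemma}\label{lem:closure}
There is $c(\kappa)>0$ such that $|\overline S|\le3|S|/\kappa$ whenever $|S|\le c(\kappa)n$. If $S$ is $\kappa$-closed, distinct defects are at distance more than $1/(4\kappa)$ in $G\setminus S$.
\end{lemma}

\begin{proof}
Adding a walk that leaves the current set adds at most $1/\kappa$ vertices and raises the excess by at least one. After $2|S|$ such steps we would have at most $3|S|/\kappa$ vertices and excess at least $|S|$, contrary to typicality. For the second claim, two nearby cycles also contradict typicality. Any other pair of nearby defects gives a short non-backtracking walk from $S$ to $S$ through free vertices.
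\end{proof}

Let $N_h$ be the number of $h$-bad edges. The next lemma says that a sparse bad set shrinks as the scale grows.

\begin{lemma}\label{lem:halve}
There are $\epsilon_0>0$ and a multiple $k'$ of $k$ such that, for all $\sigma$ and $h$, if $N_h\le\epsilon_0n$ then $N_{h+k'}\le N_h/2+o(n)$.
\end{lemma}

\begin{proof}
Take $k'=(j+1)k$ with $b^k2^{-j}\le1/4$. Let $F$ be the subgraph induced by the vertices within distance $2k'+1$ of an $h$-bad edge, so that $|F|\le CN_h$. Given $\xi>0$, take $\epsilon_0$ so small that each component $F'$ of $F$ has excess at most $\xi|F'|$. Only $o(n)$ components with fewer than $1/\xi$ vertices contain a cycle. So deleting $2\xi|F|+o(n)$ edges turns $F$ into a forest. For small $\xi$, at most $N_h/4+o(n)$ edges lie within distance $k'$ of a deleted edge.

Root each tree of the forest, and let $e$ be any other $(h+k')$-bad edge. Its descendants down to depth $k'$ lie in the forest. By \eqref{eq:branch}, two of them at depth $k$ are $(h+jk)$-bad. At most one of the two points toward the root, so one of them, $e'$, points away from it. By \eqref{eq:branch} again, $e'$ has $2^j$ descendants at depth $jk$ that are $h$-bad. These sets of descendants are disjoint for distinct $e'$, and each $e'$ arises from at most $b^k$ edges $e$. So there are at most $b^k2^{-j}N_h$ such edges $e$.
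\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:static}]
Let $\nu$ have marginal $\rho$ within $\delta$ of $p$, and put $y=\rho/p-1$. Then $\KL(\rho\|p)=(\frac12+O(\delta))|y|^2$. The entropy inequality with the function $(y(a)+y(a'))/(1+\lambda)$ gives $\KL(\nu\|\mu_2)\ge(1-O(\delta))|y|^2/(1+\lambda)$. Stability says that $b(1+\lambda)<d$. So for small $\delta$ we have $\Psi(\nu)\le-c\KL(\nu\|\mu_2)$.

Given $\sigma$ and $\nu$, the pairing is uniform among those with edge statistics $\nu$. By the Azuma inequality for switchings \cite{Wor99}, the depth-$R$ statistics are then exponentially concentrated around those of the tree-indexed chain with edge law $\nu$. That chain is close to $\mu$ when $\nu$ is close to $\mu_2$. Combining the two estimates with Markov's inequality gives, with probability $1-o(1)$,
\begin{equation}\label{eq:first}
\psi(\Omega^*\setminus\Omega_{R,\epsilon})\le e^{-c(R,\epsilon)n}.
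\end{equation}
A union bound over a net of mesh $1/n$ makes this simultaneous over $\cM$.

It remains to show that $\psi(\Omega^*)\ge e^{-o(n)}$. Let $Z_s$ be this weight for the phase $(p,K_s)$, so that $Z_0=1-o(1)$. Then
\[
\partial_s\log Z_s=\sum_{uv\in E}\pi_*\big(\phi(\sigma_u,\sigma_v)\big),\qquad \phi=(K-1)/K_s,
\]
and $\phi$ has mean zero under the tree measure of $(p,K_s)$.

Suppose that $Z_s\ge e^{-c(r+1,\epsilon_1)n/2}$, with $\epsilon_1$ and $\Phi$ as in Section~\ref{sec:overview}. By \eqref{eq:first}, $\pi_*(\Phi>1/4)$ is exponentially small. Hence $\pi_*$ is invariant under resampling a bounded set, up to an error $o(1)$. For fixed $h$, resampling around each tree-like edge gives
\[
|\partial_s\log Z_s|\le C\pi_*\Big(\sum_e|x_e^h|\Big)+o(n).
\]
Take $h=r+jk'+i$. On $\{\Phi\le1/4\}$, Lemmas~\ref{lem:halve} and \ref{lem:contract} give $\sum_e|x_e^h|\le Cn(\omega^i+b^i2^{-j})+o(n)$. Taking $i$ and then $j$ large shows that $\partial_s\log Z_s=o(n)$, uniformly in $s$. By continuity the supposition holds for all $s\le1$, and $Z_1=e^{o(n)}$.
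\end{proof}

\section{Initial analysis of bad clusters}\label{sec:bad}

Given $S\subseteq V$ and $\tau\in[q]^S$, the \emph{pinned space} is $\{\sigma:\sigma_S=\tau\}$, with the measure $\pi$ restricted to it. On this space we write $\sL=\sL_{V\setminus S}$ and $\cE(f)=\ip f{\sL f}$. The following definition covers both the low eigenfunctions and the log-Sobolev minimizers of Section~\ref{sec:var}.

\begin{defn}\label{def:critical}
Let $S$ be $\kappa$-closed with $|S|\le\kappa n$. A real function $f$ on a pinned space is \emph{$\kappa$-critical} if there is a function $W\le\kappa n$ such that the operator $\sH=\sL+U-W$ satisfies:
\begin{enumerate}
\item[(1)] $\sH f=0$;
\item[(2)] $|W(\sigma)-W(\sigma')|\,|f(\sigma')|\le\kappa|f(\sigma)-f(\sigma')|$ whenever $\sigma,\sigma'$ differ at one vertex;
\item[(3)] $\sH\succeq\sL_A-\kappa(|A|+1)$ for every set $A$ of free vertices.
\end{enumerate}
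\end{defn}

Condition (3) extends to a \emph{stopping set} $A(\sigma)$, meaning the set revealed by an algorithm that reads spins adaptively. Such an algorithm partitions the space into subcubes $Q$, and $Q$ is specified by the spins on a set $A_Q$. Apply (3) to $\one_Qg$ and $A_Q$, and sum over $Q$. This gives
\begin{equation}\label{eq:stop}
\pi(\Gamma_Ag)\le\ip g{\sH g}+\kappa\,\pi\big((|A|+1)g^2\big).
\end{equation}

\subsection{Confinement to the phase}

Choose $D_1=O(r)$ with $\omega^{D_1-r}\le b^{-r}$. Choose a positive multiple $D_2=O(r)$ of $k'$ with $b^{D_1}2^{-D_2/k'}\le1/2$, and put $D=D_1+D_2$. We use the following terms for a directed edge $e$.
\begin{itemize}
\item Its \emph{children} are its descendants at depth $D$.
\item Its \emph{block} $\Lambda_e$ is the set of vertices at depths $1,\dots,D+r-1$.
\item It is \emph{protected} if none of its descendants at depth $D_1$ is $(r+D_2)$-bad. This depends only on the spins at depth $D+r$.
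\item It is \emph{$j$-clean} if its vertices at depths $0,\dots,j$ are free, distinct, and different from its tail. \emph{Clean} means $(D+r)$-clean.
\end{itemize}

\begin{lemma}\label{lem:protect}
An unprotected edge has at least two bad children. If $N\le3\theta n$, at most $N/2+o(n)$ edges are unprotected. If $e$ is clean and protected, then for every $g$,
\begin{equation}\label{eq:heal}
\sE_{\Lambda_e}\big[\one\{|x_e^r|>\delta_0/2\}\,g^2\big]\le C\mathsf p_r\,\sE_{\Lambda_e}[g^2]+C_r\,\sE_{\Lambda_e}[\Gamma_{\Lambda_e}g].
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:branch}. At most $b^{D_1}N_{r+D_2}$ edges are unprotected, so the second follows from Lemma~\ref{lem:halve}. For a protected edge, the messages arriving at depth $r$ have norm at most $b^{-r}$. The conditional law of the spins at depths $1,\dots,r$ therefore has density at most $C$ with respect to $\mu$. So the event in \eqref{eq:heal} has conditional probability at most $C\mathsf p_r$. Now use $g^2\le2(\sE_{\Lambda_e}g)^2+2(g-\sE_{\Lambda_e}g)^2$ and the gap of the block.
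\end{proof}

\begin{lemma}\label{lem:agmon}
For large $r$ there is $c_0>0$ such that, for all small $\kappa$, every $\kappa$-critical $f$ satisfies
\[
\pi(f^2;\,N\ge\theta n)\le e^{-2c_0n}\|f\|^2 .
\]
\end{lemma}

\begin{proof}
At most $C_r\kappa n+o(n)$ edges are not clean. If $N\le3\theta n$, then up to such an error, $N$ is at most twice the number of clean protected edges with $|x_e^r|>\delta_0/2$. If $N>3\theta n$, then $N\le3U$. Since $\mathsf p_r\ll\theta$, summing \eqref{eq:heal} gives
\[
\pi(Ng^2)\le C_r\ip g{(\sL+U)g}+\tfrac18\theta n\|g\|^2\qquad\text{for all }g .
\]
We apply this to $g=e^{tN}f$, as in Agmon's method. From $\sH f=0$ we get
\[
\ip g{\sH g}=\frac12\sum_{\sigma,\sigma'}\sqrt{\pi(\sigma)\pi(\sigma')}\,f(\sigma)f(\sigma')\big(e^{tN(\sigma)}-e^{tN(\sigma')}\big)^2\le C_rt^2n\|g\|^2,
\]
where the sum is over pairs differing at one free vertex. For small $t$ and $\kappa$ it follows that $\pi(Ng^2)\le\frac14\theta n\|g\|^2$. So half of the mass of $g^2$ lies on $\{N\le\theta n/2\}$, and $\|g\|^2\le2e^{t\theta n}\|f\|^2$. Hence $\pi(f^2;N\ge\theta n)\le2e^{-t\theta n}\|f\|^2$.
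\end{proof}

\subsection{Large bad clusters cost energy}

\begin{lemma}\label{lem:explore}
Let $r$ be large, then $R$ large, then $\kappa\le d^{-3R}$, and then $n$ large. Let $\sH$ be as in Definition~\ref{def:critical}, and let $e$ be $2R$-clean. For every $g$,
\[
m_R\,\pi\big(g^2;\cB_R(e)\big)\le C_r\Big(\ip g{\sH g}+2\|g\|^2+n\,\pi(g^2;N>3\theta n)\Big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the exploration.} Reveal the descendants of $e$ down to depth $R$. If $\cB_R(e)$ holds, choose a witness by a fixed rule. Its leaves are the \emph{seeds}, and they are the first \emph{nodes}. Whenever a node is created, reveal its descendants down to depth $D$ and put its children in a queue.

After doing this for all seeds, process the queue. A child is \emph{tested} if it is clean and no vertex of its block has been revealed. In that case reveal its descendants down to depth $r$, and make it a node if it is bad. The revealed vertices, each joined to its parent, form a tree $\mathcal T$ of free vertices.

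Let $\mathsf n$ be the number of nodes, so that $m_R\one_{\cB_R(e)}\le\mathsf n\le N$. Finally, reveal $\T_e^{2R}$ and the blocks of all tested children. This gives a stopping set $A$ with $|A|\le d^{2R}+C_r\mathsf n$.

\emph{Step 2: many nodes are protected.} Suppose that $\cB_R(e)$ holds and $N\le3\theta n$. Let $\mathsf n_p$ and $\mathsf n_u$ count the protected and unprotected nodes. We show that
\begin{equation}\label{eq:many}
\mathsf n_p\ge0.4\,\mathsf n .
\end{equation}
Choose two bad children of each unprotected node. Let $Y_0$ be the subtree of $\mathcal T$ spanned by its root, the nodes and the chosen children. It has at most $Cr\mathsf n$ vertices, and each unprotected node gives a different vertex of degree at least three.

A chosen child that is clean and is not a node was not tested. So it is a leaf of $\mathcal T$, and some path of length at most $D+r$ through its descendants returns to $\mathcal T$. For each such child, add to $Y_0$ this path up to its first return, together with the path in $\mathcal T$ from there to $Y_0$. Call the resulting graph $Y$. Its only possible leaves are the root, protected nodes, and chosen children that are not clean.

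Each child of the last kind lies within distance $D+r$ of a defect. Since $Y_0$ is connected, Lemma~\ref{lem:closure} bounds their number by $C_r(1+\kappa\mathsf n)$. Summing $\deg-2$ over $Y$ gives
\[
\mathsf n_u\le\mathsf n_p+C_r(1+\kappa\mathsf n)+2\operatorname{excess}(Y).
\]
We have $|Y|\le Cr\mathsf n+d^{R+1}$. If $\mathsf n\le d^{R+1}$, then $Y$ has bounded size and its excess is at most zero. Otherwise $|Y|\le Cr\mathsf n\le Cr\theta n$, and Definition~\ref{def:typical} bounds the excess by $C\mathsf n/r$. Since $\mathsf n\ge m_R$ is large, in both cases $\mathsf n_u\le\mathsf n_p+\mathsf n/5$. This is \eqref{eq:many}.

\emph{Step 3: protected nodes cost energy.} Let $\mathsf n'$ count the protected nodes other than seeds. The event that a given edge is tested does not depend on the spins in its block, and at most $b^D\mathsf n$ edges are tested. So \eqref{eq:heal} gives
\begin{equation}\label{eq:later}
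\pi(\mathsf n'g^2)\le C\mathsf p_rb^D\,\pi(\mathsf ng^2)+C_r\,\pi(\Gamma_Ag).
\end{equation}

Let $Z$ be the largest number of leaves of a witness in which at least a quarter of the leaves are protected, with $Z=0$ if there is none. Condition on the spins outside the blocks of the tips of $e$. This determines which tips are protected, and makes the blocks independent. The conditional probability that $Z=m\ge1$ is at most
\[
(4d)^{3\ell m}\,2^m(C\mathsf p_r)^{m/4}\le e^{-2m}.
\]
So $e^Z$ has conditional mean at most $2$. The entropy inequality and the log-Sobolev inequality for the product of the blocks give
\begin{equation}\label{eq:seeds}
\pi(Zg^2)\le C_r\,\pi(\Gamma_Ag)+\|g\|^2 .
\end{equation}

At most $\mathsf n/4+Z$ seeds are protected. Hence \eqref{eq:many} implies that, for every $\sigma$,
\[
\mathsf n\le7(\mathsf n'+Z)+dn\,\one\{N>3\theta n\}.
\]
Multiply by $g^2$, integrate, and insert \eqref{eq:later}, \eqref{eq:seeds} and \eqref{eq:stop}. The coefficient of $\pi(\mathsf ng^2)$ on the right is at most $C\mathsf p_rb^D+C_r\kappa\le1/2$. Absorbing this term proves the lemma.
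\end{proof}

\section{Variational analysis of the log-Sobolev inequality}\label{sec:var}

We now fix $r$, and allow all constants to depend on it. The main estimate is that critical functions have almost no energy.

\begin{proposition}\label{prop:critical}
If $\kappa$ is small and then $n$ is large, every $\kappa$-critical $f$ satisfies $\cE(f)\le e^{-c_0n}\|f\|^2$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:lsi} assuming Proposition~\ref{prop:critical}}

Fix a small $\kappa$ as in Proposition~\ref{prop:critical}. The case $S=\emptyset$ of the next lemma is the first assertion of Proposition~\ref{prop:lsi}.

\begin{lemma}\label{lem:gap}
Let $S$ be $\kappa$-closed with $|S|\le\kappa n$. On every pinned space, $\sL+U$ has exactly one eigenvalue below $\kappa/2$.
\end{lemma}

\begin{proof}
An eigenfunction with eigenvalue $W\in[0,\kappa]$ is $\kappa$-critical. By Proposition~\ref{prop:critical} and Lemma~\ref{lem:agmon}, its eigenvalue is exponentially small. So $\kappa/2$ is not an eigenvalue for any of the phases $(p,K_s)$. The eigenvalues are continuous in $s$, so the number below $\kappa/2$ does not depend on $s$. At $s=0$ all messages vanish, $U=0$, and $\sL$ is the generator of a product chain, whose gap exceeds $\kappa$.
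\end{proof}

\begin{proof}[Proof of the log-Sobolev inequality]
Let $\alpha$ be small compared with $\kappa$. Minimize
\[
\mathcal J=\ip f{(\sL_{V\setminus S}+U)f}-\alpha\,\pi(f^2\log f^2)+\kappa|S_0|
\]
over sets $S_0\subseteq V$, pinnings $\tau$ of $S=\overline{S_0}$, and unit vectors $f\ge0$ on the pinned space. Since $S_0=\emptyset$ is allowed, it suffices to show that the minimum is at least $-e^{-cn}$. Assume that it is negative, and fix a minimizer. Then $\kappa|S_0|\le C\alpha n$. By Lemma~\ref{lem:closure},
\begin{equation}\label{eq:small}
|S|\le3|S_0|/\kappa\le C\alpha n/\kappa^2 .
\end{equation}

\emph{The minimizer is $\kappa$-critical.} It is positive on the pinned space, since raising a zero value next to a positive one lowers $\cE$ to first order. The Euler--Lagrange equation is $\sH f=0$, with
\[
W=\alpha\log f^2+\mathcal J-\kappa|S_0|\le C\alpha n .
\]

For condition (3), it suffices to bound $\ip g{(\sL_{V\setminus S'}+U-W)g}$ from below, where $S'=\overline{S_0\cup A}$ and $g\ge0$ is a unit vector supported on one pinning of $S'$. Indeed, $\sH-\sL_A$ dominates this operator, which is block diagonal in $\sigma_{S'}$. We have $\pi(g^2\log f^2)\le\pi(g^2\log g^2)$. Comparing the minimizer with $(S_0\cup A,g)$ then gives the lower bound $-\kappa|A|$.

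For condition (2), put $F=f\sqrt\psi$ and $Q(\sigma)=\sum_{v\notin S,a}F(\sigma^{v,a})/F(\sigma)$. The equation $\sH f=0$ reads
\[
Q(\sigma)=\sum_{v\notin S,a}\sqrt{\psi(\sigma^{v,a})/\psi(\sigma)}+U(\sigma)-W(\sigma).
\]
Let $\Theta=F(\sigma')/F(\sigma)$ be the largest ratio over pairs differing at a single vertex $v$. For $u\ne v$, each term of $Q(\sigma')$ at $u$ is at most the corresponding term of $Q(\sigma)$. The terms at $v$ contribute at least $\Theta-1$ to $Q(\sigma)-Q(\sigma')$. So $\Theta-1\le C+2\alpha\log\Theta$, and $\Theta\le C$. Thus $\log f$ is $C$-Lipschitz, which gives (2) for small $\alpha$.

\emph{The minimizer has small entropy.} By Proposition~\ref{prop:critical} and Lemma~\ref{lem:agmon}, $\ip f{(\sL+U)f}$ is exponentially small. We construct a second such vector. Let $\mathcal W=\{\Phi\le1\}$. By \eqref{eq:barrier}, $\pi(\mathcal W)\ge1-e^{-c_1n}$, and $\one_{\mathcal W}$ has energy at most $Cne^{-c_1n}$. Restrict $\mathcal W$ to its most likely pinning of $S$, and overwrite that pinning by $\tau$. The resulting set $\mathcal W'$ has $\pi(\mathcal W')\ge e^{-C|S|}\pi(\mathcal W)$, and the energy has grown by a factor at most $e^{C|S|}$. By \eqref{eq:small}, for small $\alpha$ we have $U=0$ on $\mathcal W'$, and the unit vector $f'=\one_{\mathcal W'}/\sqrt{\pi(\mathcal W')}$ has exponentially small energy.

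Both $f$ and $f'$ are nonnegative, so Lemma~\ref{lem:gap} shows that $\|f-f'\|$ is exponentially small. By continuity of entropy on a space of $q^n$ points,
\[
\pi(f^2\log f^2)\le-\log\pi(\mathcal W')+e^{-cn}\le C|S|+2e^{-cn}.
\]
Hence $\mathcal J\ge(\kappa-3C\alpha/\kappa)|S_0|-e^{-cn}\ge-e^{-cn}$.
\end{proof}

\subsection{A local Bochner inequality}

The rest of the paper proves Proposition~\ref{prop:critical}. Suppose that it fails. Then there is a sequence of typical graphs, phases in $\cM$ and $\kappa_i$-critical functions $f$, with $\kappa_i\to0$ and $n_i\to\infty$ as fast as we like, such that
\[
\cE(f)=1,\qquad \|f\|^2\le e^{c_0n}.
\]
By Lemma~\ref{lem:agmon}, $\pi(f^2;N\ge\theta n)\le e^{-c_0n}$. Put $h_v=\nabla_vf$ for free $v$, so that $\sum_v\|h_v\|^2=1$. For free vertices $u,v$ we have
\begin{equation}\label{eq:pairs}
\begin{gathered}
\ip{\sL_uf}{\sL_vf}=\|\nabla_uh_v\|^2\ge0\quad\text{if }\dist(u,v)\ge2,\\
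|\ip{\sL_uf}{\sL_vf}|\le C\|h_u\|\|h_v\|\quad\text{in all cases}.
\end{gathered}
\end{equation}

Expand $0=\sum_v\ip{h_v}{\nabla_v\sH f}$. Condition (2) gives $\|[\nabla_v,W]f\|\le C\kappa\|h_v\|$. Also $\|[\nabla_v,U]f\|^2\le C\pi(f^2;N\ge\theta n)$. Therefore
\begin{equation}\label{eq:bochner}
\sum_v\ip{h_v}{\sH h_v}+\sum_{\dist(u,v)\le1}\Big(\ip{\sL_uf}{\sL_vf}-\|\nabla_uh_v\|^2\Big)=o(1).
\end{equation}
In particular $\sum_v\ip{h_v}{\sH h_v}\le C$. By Lemma~\ref{lem:explore}, for large fixed $R$ and any choice of $2R$-clean edges $e_v$,
\begin{equation}\label{eq:tight}
\limsup_i\sum_v\pi\big(h_v^2;\cB_R(e_v)\big)\le C/m_R .
\end{equation}
Next apply condition (3) to $h_v$, with $A$ the set of free vertices within distance $R$ of $v$. Then \eqref{eq:bochner} gives, for every fixed $R\ge1$,
\begin{equation}\label{eq:local}
\limsup_i\sum_{\dist(u,v)\le R}\ip{\sL_uf}{\sL_vf}\le0 .
\end{equation}
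We will show that \eqref{eq:tight} and \eqref{eq:local} are incompatible.

\subsection{The contribution near defects}

For a free vertex $v$, let $\rad(v)$ be the largest radius of a ball around $v$ that is free and induces a tree. Pass to a subsequence along which the phases converge and the limits
\[
w_j=\lim_i\sum_{\rad(v)=j}\|h_v\|^2
\]
exist. Put $w_\infty=1-\sum_jw_j$. Choose $R_i\to\infty$ so slowly that $\sum_{\rad(v)\le2R_i}\|h_v\|^2\to\sum_jw_j$. All further limits in $i$ are taken along a fixed nonprincipal ultrafilter. Define
\[
\mathsf b=\lim_{R\to\infty}\lim_i\sum_{\rad(v)\ge R_i}\ \sum_{u:\,\dist(u,v)\le R}\ip{\sL_uf}{\sL_vf}.
\]
The outer limit is increasing, by \eqref{eq:pairs}.

\begin{lemma}\label{lem:near}
We have $\gamma(1-w_\infty)+\mathsf b\le0$.
\end{lemma}

\begin{proof}
Fix a large $R$. A \emph{core} is a free vertex with a pinned neighbor, or a free cycle of length at most $R$. For large $i$, Lemma~\ref{lem:closure} shows that every free edge leaving a core is $2R$-clean. For each core, let $B$ be its union with the trees $\T_e^R$ on these edges. The sets $B$ are disjoint. Let $\widetilde B\subseteq B$ be the corresponding union of pruned trees, and let $\cB$ be the union of the events $\cB_R(e)$. Both are determined by the spins outside $B$.

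Condition on those spins. Lemma~\ref{lem:pruned} gives $\sL_{\widetilde B}^2\succeq\gamma\sL_{\widetilde B}$. Outside $\cB$, the set $\widetilde B$ contains all vertices of $B$ within distance $3R/4$ of the core. Let $B'$ be the part of $B$ at distance at least $R/2$ from the core. Since \eqref{eq:pairs} also holds conditionally,
\[
\sum_{u,v\in B}\ip{\sL_uf}{\sL_vf}\ge\gamma\sum_{v\in B}\|h_v\|^2-C\sum_{v\in B'}\|h_v\|^2-C\sum_{v\in B}\pi(h_v^2;\cB).
\]
Sum over the cores and let $i\to\infty$. Vertices of $B'$ have $R/4\le\rad\le3R$, and every vertex with $\rad<R/4$ lies in some $B$. At most $dR$ edges leave a core. So by \eqref{eq:tight}, the right side is at least
\[
\gamma\sum_jw_j-C\sum_{j\ge R/4}w_j-CR/m_R .
\]

Now consider \eqref{eq:local} with radius $3R$. It contains the pairs just counted, and the pairs in the definition of $\mathsf b$ at radius $R$. Every other term is nonnegative, or comes from adjacent vertices with $R/4-1\le\rad\le R_i+1$. In the limit these contribute at least $-C\sum_{j\ge R/4-1}w_j$. Letting $R\to\infty$ proves the lemma.
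\end{proof}

\subsection{The contribution far from defects}

\begin{lemma}\label{lem:far}
We have $\mathsf b\ge c\,w_\infty$.
\end{lemma}

Lemmas~\ref{lem:near} and \ref{lem:far} give $\gamma(1-w_\infty)+cw_\infty\le0$, which is impossible. So Proposition~\ref{prop:critical} follows once we prove Lemma~\ref{lem:far}.

The idea is that, seen from a typical vertex, $f$ becomes a formal function on the tree. We show that its covariance with a sum of local functions is controlled by the variance of that sum. We then apply this to an approximation of $\sL f$, whose variance is $\mathsf b$. The dependence of $f$ on distant spins is recorded by letting functions take values in a Hilbert space.

\begin{proof}[Proof of Lemma~\ref{lem:far}]
\emph{Step 1: the limit space.} Give functions $\xi(\iota,\sigma)$ of a covering map and a configuration the norm $\|\xi\|^2=n\,\Eb_\iota\,\pi(\xi^2)$. Consider bounded sequences $(\xi_i)$ with $\xi_i$ supported on $\{\rad(\iota(o))\ge j_i\}$ for some $j_i\to\infty$. With the inner product $\lim_i\ip{\xi_i}{\xi_i'}$, they generate a Hilbert space $\cK$.

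Automorphisms of $\T$ act unitarily on $\cK$. Matrices acting on finitely many spins of $\T$ act on $\cK$ through $\iota$, and we call them local operators. They include $\nabla_x$, $\sE_B$ and multiplication by local functions. Identities and inequalities between local operators that hold for all boundary conditions also hold on $\cK$. We read $\cB_R(e)$ as the limit of these events along the ultrafilter, so Lemmas~\ref{lem:witness} and \ref{lem:pruned} remain valid.

For $x\in\T$, let $\bh_x\in\cK$ be the sequence $h_{\iota(x)}\one\{\rad(\iota(o))\ge R_i\}$. For finite $B\subset\T$, define $\bff_B$ in the same way from $(I-\sE_{\iota(B)})f$. By the choice of $R_i$, both families are equivariant, and $\|\bh_x\|^2=w_\infty$. Each $\bff_B$ is obtained from $(\bh_x)_{x\in B}$ by local operators, and
\[
\nabla_x\bff_B=\bh_x\quad(x\in B),\qquad \bff_{B_0}=(I-\sE_{B_0})\bff_B\quad(B_0\subseteq B).
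\]
Writing $|x|=\dist(o,x)$, we have
\begin{equation}\label{eq:b}
\mathsf b=\sum_{|x|\le1}\ip{\nabla_x\bh_x}{\nabla_o\bh_o}+\sum_{|x|\ge2}\|\nabla_x\bh_o\|^2,
\end{equation}
and this is finite by Lemma~\ref{lem:near}.

\emph{Step 2: the local spins have law $\mu$.} Let $\cK_0$ be the closed subspace of vectors $\xi$ such that $\one_{\cB_R(e)}\xi\to0$ as $R\to\infty$, for every $e$. It contains each $\bh_x$ by \eqref{eq:tight}, and it is preserved by local operators and automorphisms. Let $\sE_e$ be the decreasing limit of the projections $\sE_{\T_e^R}$. Lemmas~\ref{lem:witness} and \ref{lem:pruned} give $\one_{\cB_R(e)^c}(I-\sE_{\T_e^{R/2}})\preceq\gamma^{-1}\sL_{\T_e^R}$. Hence
\begin{equation}\label{eq:half}
\|\xi-\sE_e\xi\|^2\le\gamma^{-1}\sum_{y\in\T_e}\|\nabla_y\xi\|^2\qquad(\xi\in\cK_0).
\end{equation}
Let $\mathsf P_{x,j}$ be the product of the commuting projections $\sE_e$ over the edges leaving $B(x,j)$. By \eqref{eq:b} and \eqref{eq:half}, $\mathsf P_{x,j}\bh_x\to\bh_x$ as $j\to\infty$.

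Let $\cH\subseteq\cK_0$ be the subspace fixed by every $\sE_B$. A \emph{local vector} is a finite sum of terms $\phi\,\xi$, with $\phi$ a local function and $\xi\in\cH$. Every vector in $\mathsf P_{x,j}\cK_0$ is local: it is fixed by $\sE_{\{y\}}$ for $y\notin B(x,j)$, so substituting any values for the spins in $B(x,j)$ produces an element of $\cH$.

By Lemma~\ref{lem:witness}, multiplication by $\sE_{B(o,R)}\phi$ converges strongly to $\mu(\phi)$ on $\cK_0$. So for $\xi,\xi'\in\cH$,
\[
\ip\xi{\phi\,\xi'}=\ip\xi{(\sE_{B(o,R)}\phi)\,\xi'}=\mu(\phi)\ip\xi{\xi'}.
\]
Thus the closure of the local vectors is $L^2(\mu;\cH)$, and local operators act on it in the usual way. It contains every $\bh_x$ and $\bff_B$.

\emph{Step 3: covariance with the formal function.} Let $B$ be a ball of radius $R$, or a set $\T_e^R$. Put $R'=\lceil R/(1-\zeta)\rceil$, and let $\cB$ be the union of the events $\cB_{R'}$ for the half-trees that make up $B$. Lemmas~\ref{lem:witness} and \ref{lem:pruned} give $\|\one_{\cB^c}\bff_B\|^2\le Cb^{R'}w_\infty$. The crude gap bound gives $\|\bff_B\|^2\le e^{CR}w_\infty$. So for $B_0\subseteq B$,
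\begin{equation}\label{eq:tele}
|\ip\phi{\bff_B-\bff_{B_0}}|=|\ip{\sE_{B_0}\phi}{\bff_B}|\le C\sqrt{w_\infty}\,\Big(b^{R'/2}\|\sE_{B_0}\phi\|+e^{CR}\|\one_\cB\,\sE_{B_0}\phi\|\Big).
\end{equation}

Let $\phi$ be a local vector with $\mu$-mean zero, and let $B_0$ be a ball with a fixed center and radius $R-O(1)$. Lemma~\ref{lem:decay} gives $\|\sE_{B_0}\phi\|\le C_\phi\eta^{R/2}$, and Lemma~\ref{lem:witness} gives $\mu(\cB)\le de^{-m_{R'}}$. By the choice of $\zeta$, the right side of \eqref{eq:tele} decays exponentially in $R$. Hence
\[
\cF(\phi)=\lim_{R\to\infty}\ip\phi{\bff_{B(x,R)}}
\]
exists and does not depend on $x$. It is linear and invariant under automorphisms, and $\cF(\nabla_x\xi)=\ip\xi{\bh_x}$ for every local vector $\xi$.

Call a local vector $\phi$ an \emph{increment at $e$} if the only spin of $\T_e$ on which it depends is that of the root, and its $\mu$-mean given the spins outside $\T_e$ is zero. We claim that
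\begin{equation}\label{eq:increment}
|\cF(\phi)|\le C\sqrt{w_\infty}\,\|\phi\|
\end{equation}
for increments and for centered vectors depending on a single spin, with $C$ independent of the support.

For an increment, let $\bar\phi^2$ be the conditional mean of $|\phi|_\cH^2$ given the spins outside $\T_e$. Then $|\sE_{\T_e^R}\phi|_\cH\le C|x_e^R|\,\bar\phi$ pointwise. Take $B_0=\T_e^{R-1}$ and $B=\T_e^R$ in \eqref{eq:tele}. The message and the event $\cB$ depend only on spins in $\T_e$, so the bound is $C\sqrt{w_\infty}\|\phi\|e^{-cR}$. Summing over $R$ bounds $\lim_R\ip\phi{\bff_{\T_e^R}}$ as in \eqref{eq:increment}. This limit equals $\cF(\phi)$, by \eqref{eq:tele} with $B_0=\T_e^R$ and $B$ the ball of radius $R$ around its root. For a single spin, the same argument applies with balls.

\emph{Step 4: an orthogonal decomposition.} Let $(\phi_x)_{x\in\T}$ be an equivariant family of centered local vectors, and put $\Sigma=\sum_x\ip{\phi_x}{\phi_o}$. The sum converges absolutely because $b\lambda<1$. We claim that
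\begin{equation}\label{eq:dual}
\Sigma\ge0\qquad\text{and}\qquad\cF(\phi_o)^2\le C\,w_\infty\,\Sigma .
\end{equation}

We use a tree version of the Hoeffding decomposition. For a finite subtree $A$ with $|A|\ge2$, let $\mathcal V_A$ consist of the vectors depending only on $\sigma_A$ whose conditional mean given $\sigma_{A\setminus y}$ vanishes for every leaf $y$. Let $\mathcal V_{\{y\}}$ consist of the centered vectors depending only on $\sigma_y$. By induction on the support, every centered local vector is a finite sum of elements of these spaces.

Suppose that $|A|\ge2$ and that $A'$ is a subtree not containing $A$. Then $A'$ misses the half-tree beyond some leaf of $A$. By the Markov property, $\mathcal V_A$ is orthogonal to all vectors depending only on $\sigma_{A'}$. So two different spaces $\mathcal V_A$ are orthogonal unless both are indexed by single vertices. Since $\mu$ has full support, the decomposition is unique.

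Let $\Xi_A$ be the sum over $x$ of the $\mathcal V_A$-components of $\phi_x$, and let $l(A)$ be the number of leaves of $A$. The mass transport principle gives
\[
\cF(\phi_o)=\cF(\Xi_{\{o\}})+\sum_A\frac{\cF(\Xi_A)}{l(A)},\qquad
\Sigma=\sum_y\ip{\Xi_{\{y\}}}{\Xi_{\{o\}}}+\sum_A\frac{\|\Xi_A\|^2}{l(A)},
\]
where $A$ ranges over subtrees with $|A|\ge2$ that have $o$ as a leaf. Group these subtrees by the neighbor $u$ of $o$ that they contain. In each group, $\sum_A\Xi_A/l(A)$ is an increment at $(u,o)$, of squared norm at most $\sum_A\|\Xi_A\|^2/l(A)$. In view of \eqref{eq:increment}, it remains to show that
\[
\sum_y\ip{\Xi_{\{y\}}}{\Xi_{\{o\}}}\ge\tfrac14\|\Xi_{\{o\}}\|^2 .
\]
Expand in the eigenfunctions of $M$. The coefficients for an eigenvalue $t$ form an equivariant $\cH$-valued family, paired through the kernel $t^{\dist(\cdot,\cdot)}$. On such families the adjacency operator $\mathsf A$ is self-adjoint with norm at most $d$. Since $b|t|<1$, the kernel equals
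\[
(1-t^2)(1+bt^2-t\mathsf A)^{-1}\succeq\frac{1-|t|}{1+b|t|}\ge\frac14 .
\]
This proves \eqref{eq:dual}.

\emph{Step 5: conclusion.} Apply \eqref{eq:dual} to $\phi_x=\nabla_x\tilde\bh_x$, where $\tilde\bh_x=\mathsf P_{x,j}\bh_x$. As $j\to\infty$,
\[
\cF(\phi_o)=\ip{\tilde\bh_o}{\bh_o}\to w_\infty .
\]
For $|x|\ge2$, an automorphism exchanging $x$ and $o$ gives
\[
\ip{\phi_x}{\phi_o}=\ip{\nabla_o\tilde\bh_x}{\nabla_x\tilde\bh_o}\le\|\nabla_x\tilde\bh_o\|^2 .
\]
The right side vanishes for $|x|>j$. For $|x|<j$ it is at most $\|\nabla_x\bh_o\|^2$, because $\nabla_x$ commutes with $\mathsf P_{o,j}$. For $|x|=j$, let $e$ be the edge from the parent of $x$ to $x$. Then $\nabla_x\mathsf P_{o,j}\sE_e=0$, so the right side is at most $C\|\bh_o-\sE_e\bh_o\|^2$. By \eqref{eq:half}, the terms with $|x|=j$ add up to at most $C\sum_{|y|\ge j}\|\nabla_y\bh_o\|^2$, which tends to zero.

Comparing with \eqref{eq:b}, we get $\limsup_j\Sigma\le\mathsf b$. So \eqref{eq:dual} gives $\mathsf b\ge0$ and $w_\infty^2\le Cw_\infty\mathsf b$. This proves the lemma.
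\end{proof}

\begin{thebibliography}{BKMP05}\small

\bibitem[BE85]{BE85} D.~Bakry and M.~\'Emery. Diffusions hypercontractives. \emph{S\'eminaire de Probabilit\'es XIX}, 1985.

\bibitem[BKMP05]{BKMP05} N.~Berger, C.~Kenyon, E.~Mossel and Y.~Peres. Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Related Fields} 131, 2005.

\bibitem[BGPZ26]{BGPZ26} A.~Blanca, R.~Gheissari, H.~Park and X.~Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059.

\bibitem[BCDP06]{BCDP06} A.-S.~Boudou, P.~Caputo, P.~Dai Pra and G.~Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232, 2006.

\bibitem[CGG+23]{CGG23} A.~Coja-Oghlan, A.~Galanis, L.~A.~Goldberg, J.~B.~Ravelomanana, D.~\v{S}tefankovi\v{c} and E.~Vigoda. Metastability of the Potts ferromagnet on random regular graphs. \emph{Comm. Math. Phys.} 401, 2023.

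\bibitem[G\v{S}26]{GS26} A.~Galanis and D.~\v{S}tefankovi\v{c}. Low-temperature sampling via equilibrium disagreements. arXiv:2611.08416.

\bibitem[G\v{S}VY16]{GSVY16} A.~Galanis, D.~\v{S}tefankovi\v{c}, E.~Vigoda and L.~Yang. Ferromagnetic Potts model: refined \#BIS-hardness and related results. \emph{SIAM J. Comput.} 45, 2016.

\bibitem[GZ26]{GZ26} A.~Galanis and X.~Zhang. Sampling colourings of $G(n,d/n)$ down to non-reconstruction. arXiv:2611.40185.

\bibitem[GS22]{GS22} R.~Gheissari and A.~Sinclair. Low-temperature Ising dynamics with random initializations. \emph{STOC}, 2022. arXiv:2106.11296.

\bibitem[GSS25]{GSS25} R.~Gheissari, A.~Sly and Y.~Sohn. Rapid phase ordering for Ising and Potts dynamics on random regular graphs. arXiv:2505.15783.

\bibitem[H\"ag96]{Hag96} O.~H\"aggstr\"om. The random-cluster model on a homogeneous tree. \emph{Probab. Theory Related Fields} 104, 1996.

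\bibitem[JM04]{JM04} S.~Janson and E.~Mossel. Robust reconstruction on trees is determined by the second eigenvalue. \emph{Ann. Probab.} 32, 2004.

\bibitem[Kna88]{Kna88} S.~Knabe. Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets. \emph{J. Stat. Phys.} 52, 1988.

\bibitem[LS26]{LS26} Z.~Li and A.~Sly. Improved rapid phase ordering for Ising dynamics on random regular graphs. arXiv:2610.27673.

\bibitem[Mar99]{Mar99} F.~Martinelli. Lectures on Glauber dynamics for discrete spin models. \emph{Lecture Notes in Math.} 1717, 1999.

\bibitem[MSW04]{MSW04} F.~Martinelli, A.~Sinclair and D.~Weitz. Glauber dynamics on trees: boundary conditions and mixing time. \emph{Comm. Math. Phys.} 250, 2004.

\bibitem[MS13]{MS13} E.~Mossel and A.~Sly. Exact thresholds for Ising--Gibbs samplers on general graphs. \emph{Ann. Probab.} 41, 2013.

\bibitem[PS26]{PS26} V.~Paliy and Y.~Sohn. Rapid mixing within a phase for Ising models. arXiv:2610.23777.

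\bibitem[Rot81]{Rot81} O.~S.~Rothaus. Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators. \emph{J. Funct. Anal.} 42, 1981.

\bibitem[Var93]{Var93} S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. \emph{Pitman Res. Notes Math.} 283, 1993.

\bibitem[Wor99]{Wor99} N.~Wormald. Models of random regular graphs. \emph{Surveys in Combinatorics}, 1999.

\bibitem[WXY26]{WXY26} W.~Wu, Y.~Xu and K.~Yang. The sharp uniqueness threshold for the antiferromagnetic Potts model on regular trees. arXiv:2611.32635.

\end{thebibliography}
\end{document}
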